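\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\chamber}{\mathfrak C}
\newcommand{\sector}{\mathfrak D}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\supp}{supp}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
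\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title[Restriction of $p$-adic Banach representations]{Restriction of $p$-adic
Banach Representations to a Minimal Parabolic Subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 20C08, 11S37}

\begin{document}
\begin{abstract}
Let $G$ be a connected reductive group over a finite extension $F$ of
$\mathbb Q_p$ whose relative root system is simply laced, for example
$\mathrm{GL}_n(F)$, and let $B$ be a minimal parabolic subgroup. Let $\Pi$ be a
topologically irreducible admissible unitary $p$-adic Banach representation of
$G$.

We prove that $\Pi$ remains topologically irreducible on $B$ unless it embeds
into a representation induced from a proper parabolic subgroup. In all cases the
length of $\Pi|_B$ is at most the order of the Weyl group, and $\Pi|_B$
determines $\Pi$. Nothing is assumed about $p$ or about the reduction of $\Pi$
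modulo $p$.

These results follow from a generation theorem. If a proper closed $B$-stable
subspace generates an admissible unitary representation, then it is annihilated
by a non-zero linear form which is invariant under the unipotent radical of a
proper parabolic subgroup.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Let $F$ be a finite extension of $\Q_p$, let $G$ be the group of $F$-points of a
connected reductive group, and let $B$ be a minimal parabolic subgroup with
unipotent radical $U$. Induction from a Levi subgroup $M$ to $G$ passes through
a parabolic subgroup $P$. Heyer~\cite{Heyer} showed that the same holds for
pro-$p$ Iwahori--Hecke algebras, and that the Hecke algebra of $P$ has a large
image in that of $G$ even in characteristic $p$. This invites the question of
how much of the representation theory of $G$ is visible on a parabolic subgroup
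when the coefficients have residue characteristic $p$.

The question matters most for admissible unitary $p$-adic Banach
representations, the objects of the $p$-adic Langlands program. For these,
\emph{irreducible} will always mean topologically irreducible. The
correspondence for $\GL_2(\Q_p)$ is constructed by restricting to $B$, and the
theory of $(\varphi,\Gamma)$-modules shows that the non-ordinary absolutely
irreducible representations stay irreducible on $B$ \cite{BB,Colmez,CDP}. This
is a $p$-adic counterpart of Kirillov's conjecture on complex unitary
representations of $\GL_n(F)$, which was proved by Bernstein~\cite{Bernstein}.

Modulo $p$, supersingular representations were shown to be irreducible on $B$ by
Berger~\cite{Berger} for $\GL_2(\Q_p)$ and by Pa\v sk\=unas~\cite{Paskunas} for
$\GL_2(F)$. The groups $U(2,1)$ and $\SL_2(F)$ are treated in \cite{Xu,Das},
Abdellatif and Hauseux have announced results in relative rank one, and
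Vign\'eras~\cite{Vigneras08} described the principal series of split groups.
The closest precedent for our results is \cite[\S6]{Paskunas}. It is shown there
that every closed $B$-stable subspace of a unitary Banach representation of
$\GL_2(F)$ is $G$-stable, provided the reduction has finite length and each of
its constituents is supersingular or a character.

This hypothesis is restrictive. Already for $\GL_2(\Q_p)$ the reduction of a
non-ordinary representation may consist of principal series, and these are
reducible on $B$. For other groups one cannot even take finite length for
granted. The following questions therefore cannot be settled one constituent at
a time.
\begin{enumerate}[label=(Q\arabic*)]
\item Which irreducible admissible unitary Banach representations stay
irreducible on $B$, and how do the others decompose?
\item Is such a representation determined by its restriction to $B$?
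\end{enumerate}

\subsection{Main results}
We answer both questions when the relative root system $\Phi$ of $G$ is simply
laced, \emph{which we assume from now on}. This covers $\GL_n(F)$, its inner
forms, and all split groups of types $A$, $D$ and $E$. We borrow the following
term from \cite{AHV}.

\begin{defn}
A Banach representation of $G$ is \emph{left cuspidal} if it has no non-zero
continuous linear form that is invariant under the unipotent radical $U_P$ of a
proper parabolic subgroup $P$.
\end{defn}

By Frobenius reciprocity, an irreducible unitary representation is left cuspidal
if and only if it does not embed into a unitary induction from a proper
parabolic subgroup. Let $W_0$ be the Weyl group of $\Phi$.

\begin{thmintro}[Corollary~\ref{cor:irreducible},
Theorems~\ref{thm:length} and~\ref{thm:determined}]\label{thm:A}
Let $\Pi$ be an irreducible admissible unitary Banach representation of $G$.
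\begin{enumerate}[label=(\alph*)]
\item If $\Pi$ is left cuspidal, then $\Pi|_B$ is irreducible. The converse
holds if $\Phi$ is irreducible and $U$ acts non-trivially on $\Pi$.
\item In general $\Pi$ embeds into $\Ind_P^G\Sigma$ for a parabolic subgroup
$P=MU_P$ and an irreducible left cuspidal admissible unitary representation
$\Sigma$ of $M$. The Bruhat filtration induces a composition series of $\Pi|_B$.
In particular, $\Pi|_B$ has length at most $\lvert W_0\rvert$.
\item An irreducible admissible unitary Banach representation of $G$ that is
isomorphic to $\Pi$ over $B$ is isomorphic to $\Pi$ over $G$.
\end{enumerate}
\end{thmintro}

As far as we know, part (a) is new even for $\GL_2(F)$ with $F\neq\Q_p$. For
$\GL_n(F)$ and $\Pi$ with a central character it gives irreducibility on the
mirabolic subgroup, as in Kirillov's conjecture, and indeed on the intersection
of that subgroup with $B$. It applies as soon as the reduction of $\Pi$ has
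\emph{one} supersingular subquotient (Corollary~\ref{cor:one}).
Theorem~\ref{thm:A} is deduced from a statement about arbitrary admissible
representations.

\begin{thmintro}[Theorem~\ref{thm:generation-Banach}]\label{thm:B}
Let $\Pi$ be an admissible unitary Banach representation of $G$, and let
$\Pi'\subsetneq\Pi$ be a closed $B$-stable subspace whose $G$-translates span a
dense subspace. Then, for some proper parabolic subgroup $P\supseteq B$, there
is a non-zero continuous $U_P$-invariant linear form on $\Pi$ vanishing on
$\Pi'$.
\end{thmintro}

It also follows that restriction to $B$ is fully faithful on admissible unitary
representations of finite length with left cuspidal constituents
(Corollary~\ref{cor:Hom}).

Here is the idea of the proof. We pass to the smooth representation
$\pi=\Pi/\Pi_0$, where $\Pi_0$ is a lattice. Its irreducible $B$-subquotients
are spaces of sections over Bruhat cells. Let $P_\alpha$ be the parabolic
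subgroup attached to a simple root $\alpha$. The main point is that when a
$B$-stable submodule is enlarged to the $P_\alpha$-stable submodule it
generates, every cell that is added has non-zero coinvariants under the root
group $U_\alpha$. This holds however the constituents of $\pi$ are glued
together, and it survives infinite unions. We enlarge the given subspace in this
way, as in Demazure's construction, and stop just before reaching $\pi$. The
remaining quotient then turns out to be trivial on some $U_P$.

\subsection{Structure of the paper}
Section~\ref{sec:notations} fixes notation and recalls the dictionary between
Banach and smooth representations.

Section~\ref{sec:supercuspidal} proves the three facts about supersingular
representations modulo $p$ that we need. The first is their irreducibility on
$B$. We include a proof, which carries a computation of
Pa\v sk\=unas~\cite[\S\S3--4]{Paskunas} along galleries in the apartment. The
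other two facts are the only places where we use that $\Phi$ is simply laced.

Section~\ref{sec:cells} studies how a Bruhat cell can sit inside a
representation of $P_\alpha$. Section~\ref{sec:generation} proves the smooth
version of Theorem~\ref{thm:B}, and section~\ref{sec:Banach} contains the
applications to Banach representations.

\section{Notations and preliminaries}\label{sec:notations}
Fix a finite extension $E$ of $\Q_p$ with ring of integers $\cO$, uniformizer
$\varpi$ and residue field $k$.

\subsection{Roots and parabolic subgroups}
Let $T\subseteq B$ be a maximal split torus, with centralizer $Z$ and normalizer
$N$. Then $B=ZU$ and $W_0=N/Z$. We use the same letter for an element of $W_0$
and for a fixed lift in $N$. Let $\Phi^+$ and $\Delta$ be the positive and the
simple roots, $U_\gamma$ the root group of $\gamma\in\Phi$, and $\ol U$ the
opposite of $U$. Our standing assumption says that $W_0$ acts transitively on
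each irreducible component of $\Phi$. It is inherited by Levi subgroups.

Parabolic subgroups $P=MU_P$ contain $B$, and $M\supseteq Z$. We write
$\ol U_P$ for the opposite of $U_P$, put $B_M=B\cap M$, and let $\Phi_M$,
$\Delta_M$ denote the roots and simple roots of $M$. Set
\[
W^M\coloneqq\{w\in W_0\mid w(\Phi_M\cap\Phi^+)\subseteq\Phi^+\}.
\]
An element $z\in T$ \emph{contracts} a subgroup $V$ if $z^jvz^{-j}\to1$ for all
$v\in V$. There are elements of $T$ that are central in $M$ and contract $U_P$.
Their inverses contract $\ol U_P$.

For $\alpha\in\Delta$ let $n_\alpha\in N$ lift the reflection $s_\alpha$. Let
$P_\alpha=B\sqcup Bn_\alpha B$, with unipotent radical $U^\alpha$, and put
$B^\alpha\coloneqq ZU^\alpha$. The element $n_\alpha$ normalizes $B^\alpha$.

\subsection{The apartment and Hecke operators}
We follow \cite[\S2]{Heyer} and \cite{Vigneras16}. Since $\Phi$ is reduced, the
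affine roots can be labelled by pairs $A=(\gamma,j)\in\Phi\times\Z$. The
associated groups $U_A$ form a decreasing filtration of $U_\gamma$ by compact
open subgroups, and $nU_An^{-1}=U_{nA}$ for $n\in N$. Let $\sector$ be the open
cone on which all $(\gamma,0)$ with $\gamma\in\Phi^+$ are positive, and let
$\chamber\subseteq\sector$ be the chamber at its apex.

Let $I_1$ be the pro-$p$ Iwahori subgroup of $\chamber$. Then
$U_\gamma\cap nI_1n^{-1}=U_{(\gamma,j)}$, where $j$ is the least integer such
that $(\gamma,j)$ is positive on $n\chamber$. We have
$I_1=(I_1\cap B)(I_1\cap\ol U)$ and $G=BNI_1$. Let $Z_0$ be the parahoric
subgroup of $Z$. It is normal in $N$ and normalizes $I_1$. The group $N/Z_0$
contains the affine Weyl group $W^\aff$, with simple reflections $S^\aff$. For
$n\in N$, the length $\ell(n)$ is the number of walls separating $\chamber$ from
$n\chamber$.

By \cite[(6.1.2), (6.2.1), (6.2.10)]{BT}, every
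$u\in U_{(\gamma,j)}\setminus U_{(\gamma,j+1)}$ can be written as
\begin{equation}\label{eq:BT}
u=u'mu'',\qquad u',u''\in U_{(-\gamma,-j)},
\end{equation}
where $m\in N$ lifts the reflection in $W^\aff$ attached to $(\gamma,j)$.

For $s\in S^\aff$ let $A_s=(\alpha_s,j_s)$ be the affine root that vanishes on
the wall of $s$ and is positive on $\chamber$. Let $n_s\in N$ be a lift of $s$
and $\ol s$ its image in $W_0$. Put $U_s=U_{A_s}\subseteq I_1$ and
$U_s^+=U_{(\alpha_s,j_s+1)}$.

Let $\sigma$ be a smooth representation of $G$ over $k$. We let the pro-$p$
Iwahori--Hecke algebra act on $\sigma^{I_1}$ from the left, by
$T_nv=\sum_{g\in I_1nI_1/I_1}gv$. Writing $T_s=T_{n_s}$, we have
\begin{equation}\label{eq:Ts}
T_sv=\sum_{u\in U_s/U_s^+}un_sv.
\end{equation}
By \cite[Theorem~2.2]{Vigneras16}, $T_nT_{n'}=T_{nn'}$ if
$\ell(nn')=\ell(n)+\ell(n')$, and $T_s^2=c_sT_s$ for some $c_s\in k[Z_0]$.

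\subsection{Smooth representations}
Unless it is called a Banach representation, a \emph{representation} of a closed
subgroup of $G$ is a smooth representation on a torsion $\cO$-module. It is
\emph{bounded} if it is killed by a power of $\varpi$. We write $\pi_H$ for the
coinvariants under a subgroup $H$, and $\gen{SX}$ for the submodule generated by
the translates of $X\subseteq\pi$ under $S\subseteq G$.

A representation $\pi$ of $G$ is \emph{admissible} if $\pi^K[\varpi]$ is finite
for all open subgroups $K$. Its Pontryagin dual is then finitely generated over
the noetherian ring $\cO[[I_1]]$. Hence admissible representations are artinian
and closed under subquotients \cite[\S2.2]{Emerton1}. A central element $z$ acts
\emph{locally finitely} on them, meaning that every vector lies in a finite
$z$-stable submodule.

An irreducible admissible representation is \emph{supercuspidal} if it is not a
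subquotient of $\Ind_P^G\rho$ with $P\neq G$ and $\rho$ irreducible admissible.
This is equivalent to being supersingular \cite{AHHV,HV}, but we only use the
definition. By induction on the rank, every irreducible admissible
representation is a subquotient of some $\Ind_P^G\sigma$ with $\sigma$
supercuspidal.

We need two results of Emerton. Let $\pi$ be admissible and killed by $\varpi$.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} The ordinary part $\Ord_{\ol P}\pi$ for the parabolic subgroup
opposite to $P$ is an admissible representation of $M$, and
$\Hom_G(\Ind_P^G\rho,\pi)=\Hom_M(\rho,\Ord_{\ol P}\pi)$ for admissible $\rho$
\cite[Theorems~3.3.3 and~4.4.6]{Emerton1}.
\item\label{E2} The Jacquet module $\pi_{U_P}$ is an admissible representation
of $M$ \cite[\S3.6]{Emerton2}.
\end{enumerate}
Statement \ref{E2} also holds for divisible admissible $\pi$, because
$\pi_{U_P}[\varpi]$ is then a quotient of $(\pi[\varpi])_{U_P}$.

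\subsection{Banach representations}
A divisible representation $\pi$ gives a unitary Banach representation
$\widehat\pi\coloneqq\Hom_{\cO}(E,\pi)$ over $E$, with unit ball
$\Hom_{\cO}(E/\cO,\pi)$. Conversely, if $\Pi$ is unitary and $\Pi_0$ is an open
bounded stable lattice, then $\Pi=\widehat\pi$ for $\pi=\Pi/\Pi_0$. The
representation $\Pi$ is admissible in the sense of \cite{ST} if and only if
$\pi$ is. Admissible unitary Banach representations form an abelian category. We
use the following elementary facts.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} The map $X\mapsto\widehat X$ is an equivariant bijection from
the divisible submodules of $\pi$ to the closed subspaces of $\widehat\pi$.
\item\label{B2} A map of divisible representations with bounded kernel induces a
closed embedding. If the map is also surjective, it induces an isomorphism.
\item\label{B3} There is a non-zero continuous $H$-invariant linear form on
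$\widehat\pi$ if and only if $\pi_H\neq0$.
\item\label{B4} If $\pi\neq0$ is admissible, then $\widehat\pi$ is irreducible
if and only if every proper subrepresentation of $\pi$ is bounded.
\end{enumerate}
For \ref{B3}, note that the continuous dual of $\widehat\pi$ is
$\Hom_{\cO}(\pi,E/\cO)[1/p]$. For \ref{B4}, note that if $\pi'\subseteq\pi$ is a
subrepresentation, then $\varpi^j\pi'$ is divisible for large $j$, since $\pi$
is artinian.

\section{Supercuspidal representations}\label{sec:supercuspidal}
In this section $\sigma$ is a supercuspidal representation of $G$. It is a
$k$-vector space, and $\sigma^{I_1}$ is non-zero and finite-dimensional.

\subsection{Crossing a wall}
\begin{lem}\label{lem:nilpotent}
The operator $T_n$ vanishes on $\sigma^{I_1}$ if $\ell(n)$ is large enough.
\end{lem}
\begin{proof}
For $\alpha\in\Delta$ let $P$ be the parabolic subgroup with
$\Delta_M=\Delta\setminus\{\alpha\}$. Choose $t_\alpha\in T$ central in $M$ and
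contracting $\ol U_P$, and put $V=I_1\cap\ol U_P$. The Iwahori decomposition
gives
\[
T_{t_\alpha}v=\sum_{u\in V/t_\alpha Vt_\alpha^{-1}}ut_\alpha v,
\]
which is the Hecke operator used to define $\Ord_{\ol P}$. So the summand of
$\sigma^{I_1}$ on which $T_{t_\alpha}$ is invertible embeds into
$\Ord_{\ol P}\sigma$. If $\Ord_{\ol P}\sigma$ were non-zero, it would contain an
irreducible admissible $\rho$, and $\sigma$ would be a quotient of
$\Ind_P^G\rho$ by \ref{E1}. Hence $T_{t_\alpha}$ is nilpotent.

The element $t_\alpha$ translates $\sector$ into itself, parallel to all walls
of $\sector$ except that of $\alpha$. Given $n\in N$, choose $n_0\in N$ fixing
the apex with $n_0^{-1}n\chamber\subseteq\sector$. Translate this chamber by the
$t_\alpha^{-1}$ for as long as it stays in $\sector$. We obtain
\[
n=n_0\cdot\prod_{\alpha\in\Delta}t_\alpha^{e_\alpha}\cdot n_1,\qquad
e_\alpha\ge0,
\]
with $n_1\chamber\subseteq\sector$ and $\ell(n_1)$ bounded independently of $n$.
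Counting separating walls shows that the lengths of the factors add up to
$\ell(n)$. If $\ell(n)$ is large, then so is some $e_\alpha$, and $T_n$
vanishes.
\end{proof}

\begin{defn}
For $x,y\in W_0$ and $s\in S^\aff$ we draw an \emph{arrow}
$y\xrightarrow{s}x$ if $y=x\ol s$ and $x(\alpha_s)\in\Phi^+$.
\end{defn}

If $n\in N$ lifts $x$, then $nn_s$ lifts $y$, and the condition says that
$nU_sn^{-1}\subseteq U$.

\begin{lem}\label{lem:graph}
Any element of $W_0$ can be reached from any other by following arrows.
\end{lem}
\begin{proof}
If $y\neq1$, then $y(\alpha)<0$ for some $\alpha\in\Delta$. There is an arrow
from $y$ to the shorter element $ys_\alpha$. So $1$ can be reached from $y$.

Given $x\in W_0$, choose $w\in W^\aff$ with image $x$ and
$w\chamber\subseteq\sector$, and a reduced expression $w=s_1\dotsm s_r$. The
affine root $s_1\dotsm s_{i-1}A_{s_i}$ is positive on $\chamber$ and negative on
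$w\chamber$. An affine root $(\gamma,j)$ with $\gamma\in\Phi^+$ that is positive
on $\chamber$ is positive on all of $\sector$. Therefore
$\ol s_1\dotsm\ol s_{i-1}(\alpha_{s_i})<0$, and the partial products of the
$\ol s_i$ form a path from $1$ to $x$.
\end{proof}

\begin{lem}\label{lem:crossing}
Let $n\in N$, $s\in S^\aff$ and $v\in\sigma^{I_1}$.
\begin{enumerate}[label=(\alph*)]
\item\label{crossing-a} $nT_sv=\sum_{u\in U_s/U_s^+}(nun^{-1})\,nn_sv$.
\item\label{crossing-b} The vector $nv$ is a linear combination of vectors
$(nun^{-1})\,nn_sv'$ with $u\in U_s$ and $v'\in Z_0v\cup Z_0T_sv$.
\end{enumerate}
\end{lem}
\begin{proof}
Part \ref{crossing-a} restates \eqref{eq:Ts}. The same formula gives
\[
v=n_s^{-1}T_sv-\sum_{u\neq1}n_s^{-1}un_sv.
\]
We have $n_s^{-1}\in n_sZ_0$. For $u\in U_s\setminus U_s^+$ we have
$n_s^{-1}un_s\in U_sn_sZ_0U_s$ by \eqref{eq:BT}. As $U_s$ fixes $v$, part
\ref{crossing-b} follows on applying $n$.
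\end{proof}

\subsection{Restriction to \texorpdfstring{$B$}{B}}
\begin{prop}\label{prop:irreducible}
The restriction of $\sigma$ to $B$ is irreducible.
\end{prop}
\begin{proof}
Let $X\neq0$ be a $B$-stable subspace. For $x\in W_0$ with lift $n$ put
\[
X_x\coloneqq\{v\in\sigma^{I_1}\mid nv\in X\}.
\]
This space does not depend on $n$ and is stable under $Z_0$.

A suitable $T$-translate of a non-zero vector of $X$ is fixed by
$I_1\cap\ol U$. Its $I_1$-span lies in $X$, because
$I_1=(I_1\cap B)(I_1\cap\ol U)$. As $I_1$ is a pro-$p$ group, there is a
non-zero $v_0\in X_1$. By Lemma~\ref{lem:nilpotent} we can choose $m\in N$ of
maximal length such that $v\coloneqq T_mv_0$ is non-zero and lies in some $X_y$.

We claim that $v\in X_y$ implies $v\in X_x$ for every arrow
$y\xrightarrow{s}x$. Lemma~\ref{lem:crossing}.\ref{crossing-a} gives
$T_sv\in X_x$. If $\ell(n_sm)>\ell(m)$, then $T_sv=T_{n_sm}v_0$, which is zero
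by maximality. Otherwise $T_m=T_sT_{n_s^{-1}m}$, so that $T_sv=c_sv$. In both
cases $T_sv\in X_y$, and Lemma~\ref{lem:crossing}.\ref{crossing-b} proves the
claim.

By Lemma~\ref{lem:graph} we obtain $Nv\subseteq X$. Since $G=BNI_1$, it follows
that $X\supseteq\gen{Gv}=\sigma$.
\end{proof}

\begin{cor}\label{cor:coinvariants}
We have $\sigma_{U_\gamma}=0$ for all $\gamma\in\Phi$.
\end{cor}
\begin{proof}
Conjugating by $W_0$, we may assume that $\gamma$ is the highest root of its
irreducible component. Then $U_\gamma$ is normal in $B$. If
$\sigma_{U_\gamma}\neq0$, Proposition~\ref{prop:irreducible} shows that
$U_\gamma$ acts trivially, and then so do all root groups of the component.
Hence $U_P$ and $\ol U_P$ act trivially for some $P\neq G$. It follows that
$\sigma|_M$ is irreducible admissible and that $\sigma$ embeds into
$\Ind_P^G(\sigma|_M)$, a contradiction.
\end{proof}

\subsection{Supports along a root group}
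The next result says that $\sigma|_B$ does not embed into a representation
compactly induced from $B^\beta$.

\begin{prop}\label{prop:support}
Let $\beta\in\Delta$ and let $\sigma'\subsetneq\sigma$ be a $B^\beta$-stable
subspace. Then there is $f\in\sigma$ such that
\[
\supp(f)\coloneqq\{u\in U_\beta\mid u^{-1}f\notin\sigma'\}
\]
is not relatively compact.
\end{prop}
\begin{proof}
Assume that all supports are relatively compact. We have
$\supp(f+f')\subseteq\supp(f)\cup\supp(f')$ and
\[
\supp(uf)=u\supp(f),\qquad \supp(u'f)=\supp(f),\qquad
\supp(zf)=z\supp(f)z^{-1}
\]
for $u\in U_\beta$, $u'\in U^\beta$ and $z\in Z$. So the vectors with empty
support form a $B$-stable subspace of $\sigma'$. It is zero by
Proposition~\ref{prop:irreducible}.

For $n\in N$ define $j(n)$ by $U_\beta\cap nI_1n^{-1}=U_{(\beta,j(n))}$. Let
$e(n)\ge0$ be the least integer such that
\[
\supp(nv)\subseteq U_{(\beta,\,j(n)-e(n))}\qquad\text{for all }
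v\in\sigma^{I_1}.
\]
It depends only on the image of $n$ in $W_0$.
\medskip

\textit{Step~1:} We show $e=0$. Let $y\xrightarrow{s}x$ be an arrow and let $n$
lift $x$. The chambers $n\chamber$ and $nn_s\chamber$ are separated only by the
wall of $nA_s$.

If $x(\alpha_s)\neq\beta$, then $j(nn_s)=j(n)$ and
$nU_sn^{-1}\subseteq U^\beta$. Lemma~\ref{lem:crossing}.\ref{crossing-b} gives
$e(x)\le e(y)$.

If $x(\alpha_s)=\beta$, then $j(nn_s)=j(n)+1$ and
$nU_sn^{-1}=U_{(\beta,j(n))}$. The same lemma gives
$e(x)\le\max\{0,e(y)-1\}$.

Thus $e$ never increases along an arrow, so it is constant by
Lemma~\ref{lem:graph}. Arrows of the second kind exist, and hence the constant
is $0$.
\medskip

\textit{Step~2:} Let $s\in S^\aff$ be such that $\alpha_s$ lies in the
irreducible component of $\beta$. We show that $T_s$ is injective on
$\sigma^{I_1}$. As $\Phi$ is simply laced, there is $n\in N$ whose image in
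$W_0$ sends $\alpha_s$ to $\beta$. Put $j=j(n)$ and let
$0\neq v\in\sigma^{I_1}$. Then
\[
nT_sv=\sum_{u\in U_{(\beta,j)}/U_{(\beta,j+1)}}u\,nn_sv.
\]
By step~1 the support of $nn_sv$ is a non-empty subset of $U_{(\beta,j+1)}$. So
the summands have disjoint non-empty supports, and the sum is non-zero.
\medskip

The reflections of step~2 generate an infinite Coxeter group. Hence $T_n$ is
injective for elements $n$ of arbitrarily large length. This contradicts
Lemma~\ref{lem:nilpotent}.
\end{proof}

\section{Bruhat cells}\label{sec:cells}
\subsection{The Bruhat filtration}\label{subsec:Bruhat}
Let $P=MU_P$ and let $\sigma$ be a representation of $M$. We realize
$\Ind_P^G\sigma$ as the locally constant functions $f\colon G\to\sigma$ with
$f(gh)=h^{-1}f(g)$ for $h\in P$. The group $G$ acts by left translation, and we
regard such functions as sections over $G/P$.

For $w\in W^M$ put $U_w=U\cap w\ol U_Pw^{-1}$. Its roots are the
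$\gamma\in\Phi^+$ with $w^{-1}\gamma<0$, and $u\mapsto uwP$ identifies $U_w$
with $BwP/P$. Let $C_w(\sigma)$ be the representation of $B$ on the compactly
supported sections over $BwP/P$. As a module it is $C_c^\infty(U_w,\sigma)$. The
group $U_w$ acts by left translation, and $b\in wB_Mw^{-1}$ acts by
\begin{equation}\label{eq:action}
(bf)(u)=(w^{-1}bw)\cdot f(b^{-1}ub).
\end{equation}
A $B_M$-stable submodule $\sigma'\subseteq\sigma$ gives a subrepresentation
$C_w(\sigma')$.

Number the elements $w_1=1,w_2,\dotsc,w_r$ of $W^M$ by non-decreasing length.
Let $\Fil^i\subseteq\Ind_P^G\sigma$ consist of the sections vanishing on $Bw_jP$
for all $j<i$. Then $\Fil^{r+1}=0$ and
$\Fil^i/\Fil^{i+1}\cong C_{w_i}(\sigma)$.

Fix $z\in T$ central in $M$ and contracting $\ol U_P$, and put $z_w=wzw^{-1}$.
The following shrinking argument is standard, compare \cite{Vigneras08}.

\begin{lem}\label{lem:shrinking}
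Let $\sigma$ be admissible, and let $Y\subseteq C_w(\sigma)$ be a submodule
stable under $U_w$ and $z_w^{\pm1}$. Then $Y=C_c^\infty(U_w,\sigma')$ for a
submodule $\sigma'\subseteq\sigma$. If $b\in B_M$ and $wbw^{-1}$ preserves $Y$,
then $b$ preserves $\sigma'$.
\end{lem}
\begin{proof}
Let $\sigma'$ be the largest submodule with
$C_c^\infty(U_w,\sigma')\subseteq Y$. It has the stated stability by
\eqref{eq:action}. Dividing by $\sigma'$, we may assume $\sigma'=0$; the action
of $z$ remains locally finite. We must show $Y=0$.

Let $0\neq f\in Y$. Choose a compact open subgroup $V\subseteq U_w$ containing
the support of $f$, with $z_wVz_w^{-1}\subseteq V$. The $V$-span of $f$ contains
a non-zero invariant of the pro-$p$ group $V$. Hence
$\sigma_0\coloneqq\{v\in\sigma\mid 1_V\otimes v\in Y\}$ is non-zero. We have
\[
z_w^j(1_V\otimes v)=1_{z_w^jVz_w^{-j}}\otimes z^jv.
\]
Summing translates for $j=1$ shows $z\sigma_0\subseteq\sigma_0$, and so
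$z\sigma_0=\sigma_0$ by local finiteness. Thus $Y$ contains
$1_{z_w^jVz_w^{-j}}\otimes\sigma_0$ for all $j\ge0$. The $U_w$-translates of
these functions span $C_c^\infty(U_w,\sigma_0)$, which contradicts $\sigma'=0$.
\end{proof}

\begin{defn}
A \emph{cell} is a representation of $B$ isomorphic to $C_w(\sigma)$, where
$\sigma$ is a supercuspidal representation of a Levi subgroup $M$ and
$w\in W^M$. A representation of $B$ is \emph{cellular} if it has a well-ordered
increasing exhaustive filtration, continuous at limit ordinals, whose successive
quotients are cells.
\end{defn}

\begin{prop}\label{prop:cellular}
Cells are irreducible. Every $B$-subquotient of an admissible representation of
$G$ is cellular.
\end{prop}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:shrinking} and
Proposition~\ref{prop:irreducible}, applied to $M$. It implies that subquotients
of cellular representations are cellular. By the Bruhat filtration, every
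irreducible admissible representation of $G$ is then cellular. An admissible
representation is artinian, so it has a well-ordered filtration with irreducible
admissible quotients.
\end{proof}

\subsection{Coinvariants}
\begin{lem}\label{lem:coinvariants}
Let $c=C_w(\sigma)$ with $\sigma$ supercuspidal, and let $\gamma\in\Phi^+$. Then
$c_{U_\gamma}\neq0$ if and only if $w^{-1}\gamma\in\Phi^+\setminus\Phi_M$.
\end{lem}
\begin{proof}
If $w^{-1}\gamma\in\Phi^+\setminus\Phi_M$, then evaluation at $w$ is
$U_\gamma$-invariant. Assume now that this is not the case. Let $\mathcal F$ be
the closed set of $U_\gamma$-fixed points in $BwP/P$.

Let $f\in c$ have support disjoint from $\mathcal F$, and let
$V\subseteq U_\gamma$ be a compact open subgroup fixing $f$. Since $V$ is
Zariski dense in $U_\gamma$, it has no fixed point in the support of $f$. Hence
this profinite $V$-set has a finite quotient without fixed points. Cut $f$ along
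the fibres of the quotient map. The pieces belonging to one $V$-orbit are
translates of each other, and their number is divisible by $p$. So $f$ vanishes
in $c_{U_\gamma}$.

It remains to treat the quotient of $c$ given by the sections over $\mathcal F$.
If $w^{-1}\gamma<0$, then $\mathcal F$ is empty. If $w^{-1}\gamma\in\Phi_M$,
then by \eqref{eq:action} this quotient is
$C_c^\infty(\mathcal F,k)\otimes\sigma$, with $U_\gamma$ acting on the second
factor through $U_{w^{-1}\gamma}$. Its coinvariants vanish by
Corollary~\ref{cor:coinvariants}.
\end{proof}

\subsection{Cells inside representations of
\texorpdfstring{$P_\alpha$}{P(alpha)}}
Part \ref{rank-one-b} below is a variant of the adjunction theorems
\cite[Theorem~5.4]{Paskunas} and \cite[\S4]{Emerton1}.

\begin{prop}\label{prop:rank-one}
Let $\alpha\in\Delta$ and let $\rho$ be a representation of $P_\alpha$. Let
$c\subseteq\rho$ be a $B$-subrepresentation isomorphic to $C_w(\sigma)$, with
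$\sigma$ supercuspidal.
\begin{enumerate}[label=(\alph*)]
\item\label{rank-one-a} If $w^{-1}\alpha>0$, then $c$ is $P_\alpha$-stable.
\item\label{rank-one-b} If $w^{-1}\alpha<0$, then $\gen{P_\alpha c}/c$ is zero
or isomorphic to $C_{s_\alpha w}(\sigma)$, and
$C_{s_\alpha w}(\sigma)_{U_\alpha}\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
\ref{rank-one-a} Suppose not. Then $c'\coloneqq c\cap n_\alpha^{-1}c$ is a
proper $B^\alpha$-stable subspace of $c$. Let $f\in c$ and
$u\in U_{(\alpha,j)}\setminus U_{(\alpha,j+1)}$, and write $u=u'mu''$ as in
\eqref{eq:BT}. For $j\ll0$ the element $u''$ fixes $f$, while
$n_\alpha u'm\in B$. Therefore
\begin{equation}\label{eq:far}
uf\in c'\qquad\text{for all $u\in U_\alpha$ outside a compact set depending on
$f$.}
\end{equation}

Since $U_w\subseteq U^\alpha$, Lemma~\ref{lem:shrinking} gives
$c'=C_c^\infty(U_w,\sigma')$, where $\sigma'\subsetneq\sigma$ is stable under
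$B_M\cap w^{-1}B^\alpha w$. If $w^{-1}\alpha\notin\Phi_M$, this group is $B_M$.
Then $\sigma'=0$ by Proposition~\ref{prop:irreducible}, contradicting
\eqref{eq:far}.

Otherwise $\beta\coloneqq w^{-1}\alpha$ lies in $\Delta_M$, because $w\in W^M$,
and the group is $B_M\cap B^\beta$. Apply \eqref{eq:far} to $f=1_V\otimes v$,
where $V\subseteq U_w$ is compact open and $v\in\sigma$. By \eqref{eq:action} we
get $uv\in\sigma'$ for all $u\in U_\beta$ outside a compact set. This
contradicts Proposition~\ref{prop:support}, applied to $M$.
\medskip

\ref{rank-one-b} Put $w'=s_\alpha w$. Then $w'\in W^M$ and
$w'^{-1}\alpha\in\Phi^+\setminus\Phi_M$, so the last assertion follows from
Lemma~\ref{lem:coinvariants}.

The stabilizer of $w'P$ in $P_\alpha$ lies in $B$. Hence
$P_\alpha w'P/P=BwP/P\sqcup Bw'P/P$ maps equivariantly onto $P_\alpha/B$, and
the fibre over the base point $\infty$ is $Bw'P/P$. Let $\mathcal I$ be the
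representation of $P_\alpha$ on the compactly supported sections over
$P_\alpha w'P/P$. There is an exact sequence
\[
0\longrightarrow C_w(\sigma)\longrightarrow\mathcal I\longrightarrow
C_{w'}(\sigma)\longrightarrow0.
\]
As $C_{w'}(\sigma)$ is irreducible, it suffices to extend the $B$-isomorphism
$\phi\colon C_w(\sigma)\to c$ to a $P_\alpha$-equivariant map
$\gen{P_\alpha C_w(\sigma)}\to\rho$.
\medskip

\textit{Step~1:} If $g\in P_\alpha$ and both $f$ and $gf$ lie in $C_w(\sigma)$,
then $\phi(gf)=g\phi(f)$.

Choose a finite $z$-stable subspace $\sigma_1\subseteq\sigma$ containing the
values of $f$. Choose a compact open subgroup $V\subseteq U_w$, and put
$V_j=z_w^jVz_w^{-j}$. Some compact open subgroup $\ol V\subseteq U_{-\alpha}$
fixes $1_V\otimes\sigma_1\subseteq\mathcal I$ and its image under $\phi$
pointwise. Then $\ol V_j\coloneqq z_w^j\ol Vz_w^{-j}$ fixes
$1_{V_j}\otimes\sigma_1$ and its image pointwise. Since $z_w^{-1}$ contracts
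$U_{-\alpha}$, any compact subset of $U_{-\alpha}$ lies in $\ol V_j$ for all
large $j$.

Let $u\in U_w$ lie in the support of $f$. By assumption $guw\in BwP$, so
$gu\notin Bn_\alpha$. As $P_\alpha=Bn_\alpha\sqcup BU_{-\alpha}$, we can write
$gu=b\ol u$ with $b\in B$ and $\ol u\in U_{-\alpha}$. When $u$ varies, $\ol u$
stays in a compact set. For large $j$ this set lies in $\ol V_j$, and $f$ is a
sum of terms $uh$ with $u$ as above and $h\in1_{V_j}\otimes\sigma_1$. For each
term,
\[
\phi(guh)=\phi(bh)=b\phi(h)=gu\phi(h)=g\phi(uh).
\]

\textit{Step~2:} If $\sum_ig_if_i=0$ with $g_i\in P_\alpha$ and
$f_i\in C_w(\sigma)$, then $\sum_ig_i\phi(f_i)=0$.

Put $h_1=1$ and $h_2=n_\alpha$. Partition $P_\alpha/B$ into compact open sets
$\Omega_1,\Omega_2$ with $\infty\notin h_j\Omega_j$. Write $f_i=f_{i1}+f_{i2}$,
where $g_if_{ij}$ is supported over $\Omega_j$. Then $\sum_ih_jg_if_{ij}=0$ for
$j=1,2$, and all $f_{ij}$ and $h_jg_if_{ij}$ lie in $C_w(\sigma)$. Step~1 gives
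$\sum_ih_jg_i\phi(f_{ij})=0$. Cancel $h_j$ and sum over $j$.

This shows that the desired extension of $\phi$ is well defined.
\end{proof}

\begin{cor}\label{cor:added}
Let $\rho$ be a representation of $P_\alpha$ and $X\subseteq\rho$ a cellular
$B$-subrepresentation. Then every irreducible $B$-subquotient $c$ of
$\gen{P_\alpha X}/X$ satisfies $c_{U_\alpha}\neq0$.
\end{cor}
\begin{proof}
We use transfinite induction along a filtration $(X_i)$ of $X$. At a limit
ordinal $i$, the module $\gen{P_\alpha X_i}/X_i$ is the increasing union of the
images of the $\gen{P_\alpha X_j}/X_j$ for $j<i$. Each of its irreducible
subquotients therefore occurs at an earlier stage.

For a successor, let $c'$ be the image of $X_{i+1}$ in the
$P_\alpha$-representation $\rho/\gen{P_\alpha X_i}$. It is zero or a cell. There
is an exact sequence
\[
\gen{P_\alpha X_i}/X_i\longrightarrow\gen{P_\alpha X_{i+1}}/X_{i+1}
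\longrightarrow\gen{P_\alpha c'}/c'\longrightarrow0,
\]
and Proposition~\ref{prop:rank-one} applies to its third term.
\end{proof}

\section{The generation theorem}\label{sec:generation}
\begin{thm}\label{thm:generation}
Let $\pi$ be an admissible representation of $G$, and let $X\subsetneq\pi$ be a
$B$-subrepresentation with $\gen{GX}=\pi$. Then there are a parabolic subgroup
$P\neq G$ and a $P$-stable submodule $X'$ with $X\subseteq X'\subsetneq\pi$ such
that $U_P$ acts trivially on $\pi/X'$.
\end{thm}
\begin{proof}
\textit{Step~1:} Choice of $P$ and $X'$. For $x\in W_0$ let $G_x$ be the union
of the $Bx'B$ with $x'\le x$ in the Bruhat order. Then $P_\alpha G_x=G_x$ if
$s_\alpha x<x$, and $P_\alpha G_x=G_{s_\alpha x}$ otherwise. Choose $x$ of
maximal length such that $X'\coloneqq\gen{G_xX}$ is different from $\pi$. This
is possible because $\gen{G_1X}=X$, and $x$ is not the longest element because
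$\gen{GX}=\pi$. Define $P\neq G$ by
\[
\Delta_M=\{\alpha\in\Delta\mid s_\alpha x<x\}.
\]
Then $X'$ is $P$-stable, and $\gen{P_\alpha X'}=\pi$ for
$\alpha\in\Delta\setminus\Delta_M$. Put $\tau=\pi/X'$. By
Proposition~\ref{prop:cellular} and Corollary~\ref{cor:added}, every irreducible
$B$-subquotient $c$ of $\tau$ satisfies
\begin{equation}\label{eq:closed}
c_{U_\alpha}\neq0\qquad\text{for all $\alpha\in\Delta\setminus\Delta_M$.}
\end{equation}

\textit{Step~2:} Let $L$ be a Levi subgroup, $\sigma$ a supercuspidal
representation of $L$, and $w\in W^L$. We show that if $c=C_w(\sigma)$ is a
subquotient of $\tau$, then
\begin{equation}\label{eq:inside}
w^{-1}(\Phi^+\setminus\Phi_M)\subseteq\Phi^+\setminus\Phi_L.
\end{equation}
We argue by induction on the length of $w$. Write $c=Y'/Y$ with $B$-stable
$Y\subseteq Y'\subseteq\tau$. Put
\[
J=\{\beta\in\Delta\mid c_{U_\beta}=0\},
\]
and let $\Phi_J$ and $W_J$ be the root system and the Weyl group generated by
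$J$. By \eqref{eq:closed} we have $J\subseteq\Delta_M$.

Let $\beta\in J$. The group $P_\beta$ acts on $\tau$. By
Corollary~\ref{cor:added}, $c$ is not a subquotient of $\gen{P_\beta Y}/Y$, so
it embeds into $\tau/\gen{P_\beta Y}$. Suppose that its image is not
$P_\beta$-stable. By Proposition~\ref{prop:rank-one}, $s_\beta w$ is then
shorter than $w$, and $C_{s_\beta w}(\sigma)$ is a subquotient of $\tau$. In
this case \eqref{eq:inside} follows from the induction hypothesis, because
$s_\beta$ preserves $\Phi^+\setminus\Phi_M$.

We may therefore assume that the action of $B$ on $c$ extends to $P_\beta$ for
each $\beta\in J$. Conjugation by the $n_\beta$ shows that
\[
R\coloneqq\{\gamma\in\Phi^+\setminus\Phi_J\mid c_{U_\gamma}\neq0\}
\]
is stable under $W_J$. It contains $\Delta\setminus J$. Choose a cocharacter
$\mu$ of $T$ that vanishes on $\Phi_L$ and is positive on
$\Phi^+\setminus\Phi_L$. By Lemma~\ref{lem:coinvariants}, $w\mu$ is positive on
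$R$. Choose $y\in W_J$ such that $yw\mu$ is non-negative on $J$. Since
$y^{-1}(\Delta\setminus J)\subseteq R$, the cocharacter $yw\mu$ is positive on
$\Delta\setminus J$, and hence on $\Phi^+\setminus\Phi_J$. This last set is
$W_J$-stable, so $w\mu$ is positive on it as well. As it contains
$\Phi^+\setminus\Phi_M$, we obtain \eqref{eq:inside}.
\medskip

\textit{Step~3:} The group $U_P$ acts trivially on $\tau$. Let $t\in T$ be
central in $M$ and contract $U_P$. For a cell $C_w(\sigma)$ as in step~2,
\eqref{eq:inside} shows that $U_w$ and $wLw^{-1}$ are contained in $M$. By
\eqref{eq:action}, $t$ then acts on $C_c^\infty(U_w,\sigma)$ through the action
of the central element $w^{-1}tw$ of $L$ on $\sigma$. This action is locally
finite. Local finiteness is preserved by extensions and increasing unions, and
$\tau$ is cellular. So $t$ acts locally finitely on $\tau$.

A finite $t$-stable submodule of $\tau$ is fixed pointwise by some open subgroup
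$V\subseteq U_P$. It is then fixed by all $t^{-j}Vt^j$, and these groups exhaust
$U_P$.
\end{proof}

\section{Banach representations}\label{sec:Banach}
In this section all Banach representations of $G$ and of its Levi subgroups are
admissible and unitary.

\subsection{Left cuspidal representations}
\begin{thm}\label{thm:generation-Banach}
Let $\Pi$ be a Banach representation of $G$, and let $\Pi'\subsetneq\Pi$ be a
closed $B$-stable subspace whose $G$-translates span a dense subspace. Then
$\Pi/\Pi'$ has a non-zero continuous $U_P$-invariant linear form for some
$P\neq G$.
\end{thm}
\begin{proof}
By \ref{B1} we have $\Pi=\widehat\pi$ and $\Pi'=\widehat X$, with
$X\subsetneq\pi$ divisible and $B$-stable. The divisible subrepresentation
$\gen{GX}$ corresponds to a closed $G$-stable subspace containing $\Pi'$, so it
equals $\pi$. Theorem~\ref{thm:generation} gives $(\pi/X)_{U_P}\neq0$ for some
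$P\neq G$. Now apply \ref{B3}.
\end{proof}

\begin{cor}\label{cor:irreducible}
Let $\Pi$ be an irreducible Banach representation of $G$. If $\Pi$ is left
cuspidal, then $\Pi|_B$ is irreducible. The converse holds if $\Phi$ is
irreducible and $U$ acts non-trivially.
\end{cor}
\begin{proof}
The first assertion is immediate from Theorem~\ref{thm:generation-Banach}. If
$\Pi$ is not left cuspidal, then for some $P\neq G$ the vectors $uf-f$, with
$u\in U_P$ and $f\in\Pi$, span a $B$-stable subspace that is not dense. If this
subspace is zero and $\Phi$ is irreducible, then one root group acts trivially,
and hence all of them do.
\end{proof}

\begin{cor}\label{cor:Hom}
Let $\Pi$ be a Banach representation of $G$ all of whose closed
subrepresentations are left cuspidal. For example, $\Pi$ may have finite length
and left cuspidal constituents.
\begin{enumerate}[label=(\alph*)]
\item Every closed $B$-stable subspace of $\Pi$ is $G$-stable.
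\item\label{Hom-b} For every Banach representation $\Pi'$ of $G$, every
continuous $B$-equivariant linear map $\Pi'\to\Pi$ is $G$-equivariant. In
particular, an extension of $\Pi'$ by $\Pi$ that splits over $B$ splits over
$G$.
\end{enumerate}
\end{cor}
\begin{proof}
For (a), apply Theorem~\ref{thm:generation-Banach} to the closed
subrepresentation generated by the subspace. For (b), let
$\Gamma\subseteq\Pi'\oplus\Pi$ be the graph of the map, and let $\Pi''$ be the
closed $G$-subrepresentation it generates. As a representation of $B$, the
quotient $\Pi''/\Gamma$ is isomorphic to $\Pi''\cap\Pi$, which is left cuspidal.
So $\Gamma=\Pi''$ by Theorem~\ref{thm:generation-Banach}.
\end{proof}

\begin{cor}
Let $\mathcal V=\pi_{\mathrm{sm}}\otimes\pi_{\mathrm{alg}}$ be an irreducible
locally algebraic representation of $G$ over $E$ such that all proper Jacquet
modules of $\pi_{\mathrm{sm}}$ vanish. Let $\Pi$ be a Banach representation
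containing $\mathcal V$ as a dense subrepresentation. Then every non-zero
$B$-stable subspace of $\mathcal V$ is dense in $\Pi$.
\end{cor}
\begin{proof}
The representation $\pi_{\mathrm{alg}}$ has a $U_P$-stable filtration with
trivial graded pieces. Hence $\mathcal V_{U_P}=0$ for $P\neq G$, and $\Pi$ is
left cuspidal. Apply Theorem~\ref{thm:generation-Banach} to the closure of the
subspace.
\end{proof}

\begin{rmk}
For $\GL_n(F)$ with $n\ge3$, the representation $\mathcal V|_B$ itself is
reducible: a Whittaker functional shows that $\mathcal V$ has non-zero
coinvariants under the highest root group. The corollary says that no such
submodule survives in an admissible unitary completion.
\end{rmk}

\subsection{The composition series}
For a Banach representation $\Sigma=\widehat\sigma$ of $M$, the continuous
induction $\Ind_P^G\Sigma$ is the Banach representation attached to
$\Ind_P^G\sigma$. Write $C_w(\Sigma)$ for the one attached to $C_w(\sigma)$. It
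consists of the continuous functions $U_w\to\Sigma$ vanishing at infinity.

\begin{thm}\label{thm:length}
Let $\Pi$ be an irreducible Banach representation of $G$. There are a parabolic
subgroup $P=MU_P$, an irreducible left cuspidal Banach representation $\Sigma$
of $M$, and a closed embedding $\Pi\hookrightarrow\Ind_P^G\Sigma$ with the
following properties.
\begin{enumerate}[label=(\alph*)]
\item The representations $C_w(\Sigma)$ of $B$, for $w\in W^M$, are irreducible.
\item The Bruhat filtration induces a filtration of $\Pi$ by closed $B$-stable
subspaces. Its non-zero quotients are the $C_w(\Sigma)$ for $w$ in a subset
$S\subseteq W^M$ containing $1$.
\item Every chain of closed $B$-stable subspaces of $\Pi$ has at most
$\lvert S\rvert\le\lvert W_0\rvert$ strict inclusions.
\end{enumerate}
\end{thm}
\begin{proof}
Write $\Pi=\widehat\pi$, and choose $P$ minimal with $\pi_{U_P}\neq0$. The case
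$P=G$ is allowed. Let $\sigma$ be any non-zero quotient of the
$M$-representation $\pi_{U_P}$. It is divisible, and admissible by \ref{E2}. By
minimality of $P$, all its proper Jacquet modules vanish. So
Theorem~\ref{thm:generation}, applied to $M$, shows:
\begin{equation}\label{eq:no-generator}
\text{no proper $B_M$-subrepresentation of $\sigma$ generates $\sigma$ under
$M$.}
\end{equation}

Frobenius reciprocity gives a non-zero map $\pi\to\Ind_P^G\sigma$. Its kernel is
bounded by \ref{B4}. For a $B$-subrepresentation $X\subseteq\pi$, let
$\Fil^i_\sigma X$ be the preimage of $\Fil^i$ in $X$. Then
$\Fil^{r+1}_\sigma X$ is bounded. By Lemma~\ref{lem:shrinking},
\[
\Fil^i_\sigma X/\Fil^{i+1}_\sigma X=C_{w_i}\bigl(\sigma_i(X)\bigr)
\]
for a $B_M$-stable submodule $\sigma_i(X)\subseteq\sigma$.
\medskip

\textit{Step~1:} Choice of $\sigma$. Let $i(\sigma)$ be the largest $i$ such
that $\Fil^i_\sigma\pi$ is unbounded. Choose $\sigma$ such that $i=i(\sigma)$ is
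as large as possible. Then $\sigma_i(\pi)$ is unbounded.

Let $\sigma'\subsetneq\sigma$ be an $M$-subrepresentation. The preimage of
$C_{w_i}(\sigma_i(\pi)\cap\sigma')$ in $\Fil^i_\sigma\pi$ lies in
$\Fil^{i+1}_{\sigma/\sigma'}\pi$, which is bounded by the choice of $\sigma$.
Hence $\sigma_i(\pi)\cap\sigma'$ is bounded for every such $\sigma'$. In
particular $\sigma_i(\pi)$ lies in no proper $M$-subrepresentation, so
$\sigma_i(\pi)=\sigma$ by \eqref{eq:no-generator}. It follows that every
$\sigma'$ is bounded. Using \eqref{eq:no-generator} once more, we find that
\begin{equation}\label{eq:bounded}
\text{every proper $B_M$-subrepresentation of $\sigma$ is bounded.}
\end{equation}
So $\Sigma\coloneqq\widehat\sigma$ is irreducible and left cuspidal, and $\Pi$
embeds into $\Ind_P^G\Sigma$ by \ref{B2}. Assertion (a) follows from
\eqref{eq:bounded}, Lemma~\ref{lem:shrinking} and \ref{B1}.
\medskip

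\textit{Step~2:} Proof of (b) and (c). Put
$S(X)=\{w_j\mid\sigma_j(X)=\sigma\}$ and $S=S(\pi)$. We have $1\in S$, because
$\pi\to\sigma$ is surjective. By \eqref{eq:bounded}, $\sigma_j(X)$ is bounded
when $w_j\notin S(X)$.

Thus $\Fil^j_\sigma\pi$ is an iterated extension of divisible and bounded
modules. Hence $\varpi^e\Fil^j_\sigma\pi$ is divisible for large $e$ and all
$j$. These submodules correspond to the closed subspaces of $\Pi$ cut out by the
Bruhat filtration. By \ref{B2} the successive quotients are $C_{w_j}(\Sigma)$
for $w_j\in S$ and zero otherwise. This proves (b).

Finally, let $X\subseteq X'$ be divisible $B$-subrepresentations with
$S(X)=S(X')$. Then $X'/X$ is both bounded and divisible, so it is zero. This
proves (c).
\end{proof}

\begin{cor}\label{cor:one}
Let $\Pi$ be an irreducible Banach representation of $G$. If
$\Pi_0/\varpi\Pi_0$ has a supercuspidal subquotient, then $\Pi$ is left cuspidal
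and $\Pi|_B$ is irreducible.
\end{cor}
\begin{proof}
Let $\pi=\Pi/\Pi_0$, and take $P$ and $\sigma$ as in the preceding proof. If
$\varpi^e$ kills the kernel of $\pi\to\Ind_P^G\sigma$, then $\pi=\varpi^e\pi$ is
a quotient of the image. So $\pi[\varpi]\cong\Pi_0/\varpi\Pi_0$ is a subquotient
of $\Ind_P^G\sigma$. The latter has a well-ordered filtration whose quotients
are induced from irreducible admissible representations of $M$. The hypothesis
therefore forces $P=G$. Hence $\Pi$ is left cuspidal, and
Corollary~\ref{cor:irreducible} applies.
\end{proof}

\subsection{Recovering the representation}
\begin{thm}\label{thm:determined}
Let $\Pi$ and $\Pi'$ be irreducible Banach representations of $G$. If
$\Pi|_B\cong\Pi'|_B$, then $\Pi\cong\Pi'$.
\end{thm}
\begin{proof}
Write $\Pi=\widehat\pi$ and $\Pi'=\widehat{\pi'}$. Take $P$ and
$\Sigma=\widehat\sigma$ for $\Pi$ as in Theorem~\ref{thm:length}, with the
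$P$-equivariant surjection $q\colon\pi\to\sigma$. Compose with a $B$-isomorphism
$\Pi'\to\Pi$, scaled so that it respects the lattices. This gives a
$B$-equivariant surjection $q'\colon\pi'\to\sigma$. It factors through the
admissible divisible $M$-representation $\pi'_{U_P}$. By
Corollary~\ref{cor:Hom}.\ref{Hom-b}, applied to $M$, the map $q'$ is
$P$-equivariant. So $q+q'$ induces a $G$-equivariant map
\[
\iota\colon\pi\oplus\pi'\longrightarrow\Ind_P^G\sigma,
\]
which is non-zero on both summands.

Assume $\Pi\not\cong\Pi'$. Then the only proper non-zero closed
subrepresentations of $\Pi\oplus\Pi'$ are the two summands. Hence the kernel of
$\iota$ is bounded. Let $K=\iota^{-1}(\Fil^2)$, which is the kernel of $q+q'$.
By Lemma~\ref{lem:shrinking}, $K$ is an iterated extension of a bounded module
and of representations $C_w(\sigma')$ with $1\neq w\in W^M$.

Such a $w$ does not lie in the Weyl group of $M$, so $U_w\cap U_P$ contains a
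root group $U_\gamma$. It acts on $C_c^\infty(U_w,\sigma')$ by translation.
Every function is a sum of pieces, each of which is in turn a sum of $p^j$
translates of a single function, with $j$ as large as we like. So
$C_w(\sigma')_{U_P}=0$, and $K_{U_P}$ is bounded.

On the other hand, since $q'$ is surjective, $(f,f')\mapsto q(f)$ is a
$U_P$-invariant surjection from $K$ onto the unbounded module $\sigma$. This is
a contradiction.
\end{proof}

\begin{rmk}
The hypothesis that $\Phi$ is simply laced was used in
Corollary~\ref{cor:coinvariants} and in step~2 of
Proposition~\ref{prop:support}, in both cases to move one root to another by the
Weyl group. We do not know whether these two statements, or
Theorems~\ref{thm:A} and~\ref{thm:B}, hold for the remaining root systems.
\end{rmk}

\end{document}
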